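\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\av}[1]{\langle #1\rangle_q}
\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}

\title[Non-vanishing with restricted root number beyond one half]{More than half of the Dirichlet $L$-functions with restricted root number do not vanish at the central point}
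\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix an arc of the unit circle. We show unconditionally that, for almost all moduli $q$, more than half of the even primitive characters modulo $q$ with root number in this arc satisfy $L(1/2,\chi)\neq0$. For arcs of length $q^{-o(1)}$ we obtain the proportion $1/2-o(1)$. The main input is a bound for products of four Dirichlet polynomials, of total length up to $q^{2-\ve}$, weighted by a power of the root number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chowla's conjecture, as it is now usually quoted, says that $L(1/2,\chi)\ne0$ for every primitive Dirichlet character $\chi$. Balasubramanian and Murty \cite{BM92} proved this for a positive proportion of the characters to a large prime modulus, and Iwaniec and Sarnak \cite{IS99} reached $1/3$ for all large moduli. Khan, Mili\'cevi\'c and Ngo \cite{KMN22} obtained $5/13$ for primes. Durkan and Pearce-Crump \cite{DP26} obtained $3/8$ for all moduli and $5/13$ for almost all.

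The proportion $1/2$ has been a barrier. It is what the one-level density gives for a single modulus under the generalized Riemann hypothesis (GRH), and what the known mollifiers approach after an average over the modulus. Pratt \cite{Pra19} announced $0.50073$ on average, but the calculation contains an error; see \v Cech and Matom\"aki \cite{CM25}. Drappeau, Pratt and Radziwi\l\l\ \cite{DPR23} pass $1/2$ on average under GRH.

For primitive $\chi$ modulo $q$ put $\epsilon(\chi)=\tau(\chi)/\sqrt q=e(\theta_\chi)$, where $\tau(\chi)$ is the Gauss sum. When $\chi$ is even this is the root number of $L(s,\chi)$. Restrictions on $\theta_\chi$ were studied by Hough \cite{Hou16} for large values, and in \cite{BFKMMS23,BzV26} for non-vanishing in related families. Earnst \cite{Ear26} proved that, for prime $q$, a proportion $1/25-o(1)$ of the characters with $\theta_\chi$ in a fixed interval have $L(1/2,\chi)\ne0$. He also obtained a positive proportion in intervals of length $q^{-\eta}$ with $\eta<1/480$.

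In this paper we pass $1/2$ unconditionally, for almost all moduli and inside every interval.

\subsection{Statement of Results}
All moduli $q$ satisfy $q\not\equiv2\pmod4$, and $q\sim Q$ means $Q<q\le2Q$. Let $\varphi^+(q)$ count the even primitive characters modulo $q$. For an interval $I\subset\R/\Z$ of length $|I|$, let $\varphi^+(q,I)$ count those with $\theta_\chi\in I$, and let $N(q,I)$ count those with
\[
\theta_\chi\in I\quad\text{and}\quad |L(1/2,\chi)|>1/\log q .
\]

\begin{thm}\label{thm:main}
Let $\beta>0$ be sufficiently small and let $Q\ge Q_0(\beta)$. For all but $O(\beta Q)$ moduli $q\sim Q$, every interval $I$ with $|I|\ge\beta$ satisfies $\varphi^+(q,I)\ge\frac12|I|\varphi^+(q)$ and
\[
N(q,I)\ge\Big(\frac12+\frac{\beta^{12}}4\Big)\varphi^+(q,I).
\]
The implied constant is absolute.
\end{thm}

\begin{cor}\label{cor:main}
Let $I$ be an interval of positive length. Then $N(q,I)>\frac12\varphi^+(q,I)$ for all $q$ outside a set of density zero. Moreover, there is $c(I)>0$ such that for large $Q$
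\[
\sum_{q\le Q}N(q,I)\ge\Big(\frac12+c(I)\Big)\sum_{q\le Q}\varphi^+(q,I).
\]
\end{cor}

Just below $1/2$, the intervals may shrink.

\begin{thm}\label{thm:short}
Let $\ve,\eta>0$ and $Q\ge Q_0(\ve,\eta)$. For all but $O(\eta Q/\ve)$ moduli $q\sim Q$, every interval $I$ with $|I|\ge Q^{-\eta}$ satisfies $\varphi^+(q,I)=(1+o(1))|I|\varphi^+(q)$ and
\[
N(q,I)\ge(1/2-\ve)\,\varphi^+(q,I).
\]
The implied constant is absolute for $\ve\le1/40$.
\end{thm}

\begin{rmk}
The proofs use a prime factor of $q$ of small polynomial size, so they say nothing about prime moduli. The excess over $1/2$ is small and depends on $|I|$. The threshold $Q_0(\beta)$ is ineffective, because we use Siegel's theorem.
\end{rmk}

These results rest on bounds for weighted moments. Write $\av{\,\cdot\,}$ for the average over even primitive characters modulo $q$. Fix $0\le\delta\le\Delta\le1/100$ with $\Delta>0$. A \emph{smooth factor} and a \emph{M\"obius factor} of length $N$ are, respectively,
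\[
\sum_n\frac{\chi(n)}{\sqrt n}W\Big(\frac nN\Big),\qquad \sum_n\frac{\mu(n)\chi(n)}{\sqrt n}W\Big(\frac nN\Big),
\]
with $W$ smooth and supported in $[1/2,2]$. The constant $1$ is a factor of either kind.

Take two smooth factors, and two M\"obius factors of length $\ll Q^{1/2+\delta}$. Let $U(\chi)=\sum u_a\chi(a)$ be the product of some of these four, and $V(\chi)=\sum v_b\chi(b)$ the product of the others. Let $A$ and $B$ be the products of the corresponding lengths. We call $F=U\ol V$ a \emph{block} if
\begin{equation}\label{eq:length}
AB\ll Q^{2-2\Delta}.
\end{equation}

\begin{thm}\label{thm:k2}
Let $F$ be a block, $|k|\ge2$ and $2\le P\le Q^{\Delta/3}$. Then, with $p$ running over primes,
\begin{equation}\label{eq:weighted}
\sum_{p\sim P}\ \sum_{q\sim Q,\ p\| q}\big|\av{\epsilon^kF}\big|\ll|k|^{1/2}Q^{1+\delta+\ve}P^{-1/4}.
\end{equation}
\end{thm}

This is false for $k=-1$, since a smooth factor of length $q$ correlates with $\epsilon(\chi)$. The following substitute is enough for us.

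\begin{thm}\label{thm:k1}
Let $F$ be a block.
\begin{enumerate}
\item[(a)] Suppose that $A\ll Q^{1-\Delta}$ and that $V$ contains a M\"obius factor. For $k=-1$ and $2\le P\le Q^{\Delta/3}$, the left side of \eqref{eq:weighted} is $\ll Q^{1+\delta+\ve}P^{-1/160}$.
\item[(b)] Suppose that $B\ll Q^{1-\Delta}$. Suppose also that either $A\ll BQ^{1-\Delta}$, or $U$ contains both M\"obius factors and each has length at least $Q^{2/5}$. Let $q_0$ be the part of $q$ composed of primes up to $(\log Q)^{100}$. Then, for fixed $C$,
\[
\sum_{q\sim Q,\ q_0\le(\log Q)^C}\big|\av{\epsilon^{-1}F}\big|\ll Q(\log Q)^{-10}.
\]
\end{enumerate}
\end{thm}

\subsection{Remarks}
As in \cite{Ear26}, we detect $\theta_\chi\in I$ by a Fourier series and so meet moments weighted by $\epsilon(\chi)^k$. We do not convert these into bilinear forms with hyper-Kloosterman sums. If $\chi=\xi\psi$ with coprime moduli $p$ and $r$, then
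\begin{equation}\label{eq:twist}
\epsilon(\chi)=\xi(r)\psi(p)\epsilon(\xi)\epsilon(\psi).
\end{equation}
Cauchy--Schwarz in $\psi$ removes $\psi(p)\epsilon(\psi)$, and the saving comes from the oscillation of $\xi(r)$ in $r$. We capture it by passing to the complementary divisor, as in the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS11}. Factorable moduli were used against root numbers, with a different application of Cauchy--Schwarz, by Radziwi\l\l\ and Yang \cite{RY23}. Our use of the functional equation at the complementary modulus is in the spirit of \cite{CLMR24}.

We work with the real part of $L(1/2,\chi)M(\chi)$, where $M$ is a mollifier. This amounts to using the two-piece mollifier of Michel and VanderKam \cite{MV00}. Theorem~\ref{thm:k2} permits any length below $Q^{1/2}$, which gives Theorem~\ref{thm:short}. For Theorem~\ref{thm:main} we take length $Q^{1/2+\delta}$ and gain a multiple of $\delta$ in the main term. The only term that then violates \eqref{eq:length} is the square of the product of two tails, one from $L(1/2,\chi)$ and one from $M$. We bound it by positivity and the large sieve. It has size $O(\Delta^2)$, and we can take $\Delta=\delta^{2/3}$. Separating the tail of an approximate functional equation in this way is familiar from the fourth moment; see \cite{Sou07}.

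\section{Setup}

Put $\cL=\log Q$. Implied constants may depend on $\delta$, $\Delta$ and $\ve$. In bounds for blocks they also depend, polynomially, on finitely many derivatives of the weights $W$. A star restricts a sum to primitive characters. For a smooth function $w$ on $[0,\infty)$ of bounded support, put
\[
S_w(\chi)=\sum_n\frac{\chi(n)}{\sqrt n}\,w\Big(\frac{\log n}{\cL}\Big),\qquad
M_w(\chi)=\sum_m\frac{\mu(m)\chi(m)}{\sqrt m}\,w\Big(\frac{\log m}{\cL}\Big).
\]
We abbreviate $L=L(1/2,\chi)$ and $\epsilon=\epsilon(\chi)$, so that $L=\epsilon\ol L$ for even primitive $\chi$.

\begin{prop}[Approximate functional equations]\label{prop:afe}
There are smooth real functions $\Upsilon$, $\Psi_q$, $\Theta_q$, supported in $[0,1+2\Delta]$, $[0,\frac12+\Delta]$, $[0,1+\Delta]$ respectively, with $\Upsilon(0)=1$, such that for even primitive $\chi$ modulo $q\sim Q$ we have, up to $O(Q^{-10})$,
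\begin{gather}
L=S_\Upsilon,\qquad L=S_{\Psi_q}+\epsilon\,\ol{S_{\Psi_q}},\label{eq:afe1}\\
|L|^2=2\sum_{n_1,n_2}\frac{\chi(n_1)\ol\chi(n_2)}{\sqrt{n_1n_2}}\,\Theta_q\Big(\frac{\log n_1n_2}{\cL}\Big),\label{eq:afe2}\\
L^2=\sum_{n_1,n_2}\frac{\chi(n_1n_2)+\epsilon^2\,\ol\chi(n_1n_2)}{\sqrt{n_1n_2}}\,\Theta_q\Big(\frac{\log n_1n_2}{\cL}\Big).\label{eq:afe3}
\end{gather}
Uniformly for real $q\in[Q,2Q]$ we have $\Psi_q\to\Psi$, $\Theta_q\to\Theta$ and $q\,\partial_q\Psi_q\to0$ in $C^\infty$ as $Q\to\infty$. Here $\Psi=1$ on $[0,\frac12-\Delta]$, $0\le\Psi\le1$ and $|\Psi'|\le2/\Delta$, while $\Theta=1$ on $[0,1-\Delta]$ and $\int_0^\infty\Theta=1$.
\end{prop}

\begin{proof}
The first formula holds by Poisson summation if $\Upsilon=1$ on $[0,1+\Delta]$. For the others, apply \cite[Theorem 5.3]{IK04} to $L(s,\chi)$, $L(s,\chi)L(s,\ol\chi)$ and $L(s,\chi)^2$ with balancing parameter $Q^z$. Average over $z$ against an even smooth probability density $\kappa\le2/\Delta$ supported in $[-\Delta/2,\Delta/2]$. If $V_1,V_2$ are the usual cutoffs in degrees one and two, the resulting weights are
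\[
\int\kappa(x-y)V_1(Q^y/\sqrt q)\,dy,\qquad\int\kappa(x-y)V_2(Q^y/q)\,dy .
\]
They tend to $\kappa*1_{(-\infty,1/2]}$ and $\kappa*1_{(-\infty,1]}$ in $C^\infty$, and changing $q$ translates them by a multiple of $\log(q/Q)/\cL$. Their negligible tails are removed by fixed smooth cutoffs.
\end{proof}

\begin{prop}[Orthogonality]\label{prop:orth}
For $q\sim Q$ we have $\av{\epsilon^{\pm1}}\ll Q^{-1/2+\ve}$. For a block $F$,
\[
\av F=\sum_{(a,q)=1}u_a\ol{v_a}+O(Q^{-\Delta+\ve}).
\]
\end{prop}

\begin{proof}
Use $\sum^*_\chi\chi(n)=\sum_{d\mid(q,n-1)}\mu(q/d)\varphi(d)$ for $(n,q)=1$. The first claim follows because the sum of $e(t/q)$ over units $t\equiv\pm1\pmod d$ has modulus at most $1$. For the second, $u_av_b\ll Q^\ve(AB)^{-1/2}$, and there are $O(AB/d)$ pairs $a\ne b$ with $a\equiv\pm b\pmod d$.
\end{proof}

We use the additive large sieve, and the multiplicative large sieve in the form \cite{Gal70}
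\begin{equation}\label{eq:ls}
\sum_{c\le C}\ \sums_{\chi\bmod c}\int_{-T}^T\Big|\sum_{n\le N}a_n\chi(n)n^{-it}\Big|^2dt\ll(N+C^2T)\sum|a_n|^2\qquad(T\ge1).
\end{equation}
We also use its dual, and its version without the integral.

Let $\Pi(\chi,t)$ denote a factor of length $N$ in which $\chi(n)$ is replaced by $\chi(n)n^{-it}1_{(n,l)=1}$. For $C,T,l,N\le Q^{O(1)}$,
\begin{equation}\label{eq:eighth}
\sum_{1<c\le C}\ \sums_{\chi\bmod c}\int_{-T}^T|\Pi(\chi,t)|^8dt\ll Q^\ve
\begin{cases}(CT)^2&\text{for a smooth factor},\\ N^4+C^2T&\text{for a M\"obius factor}.\end{cases}
\end{equation}
The second bound is \eqref{eq:ls} for $\Pi^4$. For the first, Mellin inversion replaces $\Pi$ by $L(1/2+it,\chi)$. The approximate functional equation replaces this by polynomials of length $(CT)^{1/2+\ve}$, and we apply \eqref{eq:ls} to their fourth powers. The same bounds with $T=1$ hold without the integral.

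The next observation removes divisibility conditions.

\begin{lem}\label{lem:split}
Let $\alpha(m)$ be the coefficients of a product of at most four factors, each possibly twisted by a character. Then $\sqrt s\,\alpha(sm)$ are the coefficients of a sum of at most $\tau_4(s)$ products of the same shape, with multipliers of modulus at most $1$. In each product the factors carry coprimality conditions, and their lengths are divided by integers whose product is $s$.
\end{lem}

\begin{proof}
If $s\mid n_1n_2n_3n_4$, there is a unique factorization $s=c_1c_2c_3c_4$ with $c_i\mid n_i$ and $(n_i/c_i,c_{i+1}\cdots c_4)=1$. Also $\mu(cn)=\mu(c)\mu(n)1_{(n,c)=1}$.
\end{proof}

We need three further known estimates. For a non-trivial character $\lambda$ modulo a prime $p$, the bounds of P\'olya--Vinogradov and Burgess \cite[Chapter 12]{IK04} give
\begin{equation}\label{eq:burgess}
\sum_{l\le H}\lambda(l)\ll p^\ve\sigma(H),\qquad\sigma(H):=\min\big(p^{1/2},H^{1/2}p^{3/16}\big).
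\end{equation}
Next, let $\Pi$ be a M\"obius factor of length $N\ge Q^{1/10}$, let $\chi$ have modulus at most $\cL^{O(1)}$, and let $l,|t|\le Q^{O(1)}$. The Vinogradov--Korobov zero-free region and Siegel's theorem give, for every $C'$,
\begin{equation}\label{eq:sw}
\Pi(\chi,t)\ll N^{1/2}\cL^{-C'}.
\end{equation}
In the last estimate we write $\epsilon(\xi)=\tau(\xi)/\sqrt p$ for the trivial character also.

\begin{prop}[Katz]\label{prop:katz}
If $\{\alpha_1,\dots,\alpha_n\}$ and $\{\beta_1,\dots,\beta_n\}$ are different multisets of characters modulo a prime $p$, then
\[
\sum_{\xi\bmod p}\ \prod_{i\le n}\epsilon(\xi\alpha_i)\ol{\epsilon(\xi\beta_i)}\ll n\sqrt p .
\]
\end{prop}

\begin{proof}
Cancelling common characters changes the sum by $O(n)$, so we may assume the multisets are disjoint. The sum is then $(p-1)p^{-n}$ times the value at $1$ of a hypergeometric sum of type $(n,n)$. That value is at most $np^{n-1/2}$ in modulus by \cite[Theorem 8.4.2]{Kat90}.
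\end{proof}

\section{Weighted moments}

We prove Theorems~\ref{thm:k2} and \ref{thm:k1}(a) together, and then Theorem~\ref{thm:k1}(b).

\subsection{Removing the large root number}
Let $k\ne0$, and put $X=AB$ and $R=Q/P$. By \eqref{eq:length},
\begin{equation}\label{eq:room}
p^2X\ll R^2\qquad(p\sim P).
\end{equation}
Write $q=pr$ and $\chi=\xi\psi$, and detect even characters by $\frac12(\chi(1)+\chi(-1))$. For either sign put $\omega(\xi)=\xi(\pm1)\epsilon(\xi)^k$ if $\xi\ne1$, and $\omega(1)=0$. Let $W_0\ge1_{[1/2,2]}$ be smooth and supported in $[1/4,4]$. By \eqref{eq:twist} and Cauchy--Schwarz, the left side of \eqref{eq:weighted} is $\ll Q^\ve\sum_\pm(Q\sum_p\cV_p)^{1/2}$, where
\[
\cV_p=\sum_{(r,p)=1}\frac{W_0(r/R)}{\varphi(r)}\sum_{\psi\bmod r}\Big|\frac1{p-1}\sum_{\xi\bmod p}\omega(\xi)\xi(r)^kF(\xi\psi)\Big|^2 .
\]
Imprimitive $\psi$ have been included by positivity. It suffices to prove
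\begin{equation}\label{eq:goal}
\sum_{p\sim P}\cV_p\ll Q^{1+2\delta+\ve}\begin{cases}|k|P^{-1/2}&\text{in Theorem~\ref{thm:k2}},\\ P^{-1/80}&\text{in Theorem~\ref{thm:k1}(a)}.\end{cases}
\end{equation}

Open the square, call the two characters $\xi\rho$ and $\xi$, and put $\lambda=\rho^k$. Orthogonality in $\psi$ gives
\begin{equation}\label{eq:open}
\cV_p=\sum_{\rho\bmod p}\ \sum_{(mn,p)=1}\alpha_\rho(m)\ol{\beta_\rho(n)}\,G_\rho(m\ol n)\sum_{\substack{r\mid m-n\\(r,mn)=1}}\lambda(r)W_0\Big(\frac rR\Big),
\end{equation}
where
\[
\alpha_\rho(m)=\sum_{ab=m}\rho(a)u_av_b,\qquad\beta_\rho(n)=\sum_{ab=n}\rho(b)u_av_b,\qquad
G_\rho(y)=\frac1{(p-1)^2}\sum_\xi\omega(\xi\rho)\ol{\omega(\xi)}\xi(y).
\]
The sequences $\alpha_\rho,\beta_\rho$ are $\ll Q^\ve X^{-1/2}$ and are supported on integers $\asymp X$.

There are at most $|k|$ characters $\rho$ with $\lambda=1$. Before the sum over $\psi$ is executed, their contribution to $\cV_p$ is at most
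\[
\frac{|k|}{(p-1)^2}\sum_{\xi\ne1}\ \sum_{(r,p)=1}\frac{W_0(r/R)}{\varphi(r)}\sum_{\psi\bmod r}|F(\xi\psi)|^2 .
\]
Write $r=dl$, where $d\sim D$ is the conductor of $\psi$. For fixed $l$, the characters $\xi\psi$ come from non-trivial primitive characters of conductor at most $4DP$. Each occurs $O(\cL)$ times as $p$ varies. By H\"older's inequality and \eqref{eq:eighth}, these terms contribute to \eqref{eq:goal}
\[
\ll|k|P^{-2}Q^\ve\max_{D\ll R}D^{-1}\cdot DP\,(DP+Q^{1+2\delta})\ll|k|Q^{1+2\delta+\ve}P^{-1}.
\]

From now on $\lambda\ne1$, so $\rho\ne1$. Proposition~\ref{prop:katz} gives
\begin{equation}\label{eq:G1}
G_\rho(1)\ll|k|p^{-3/2}.
\end{equation}
Hence the terms $m=n$ of \eqref{eq:open} contribute $O(|k|Q^{1+\ve}P^{-1/2})$ to \eqref{eq:goal}.

\subsection{The complementary divisor}
Fix the sign of $m-n\ne0$ and the exponent $j\ge0$ with $p^j\|m-n$, and put $R_j=p^jR$. Since $r\mid m-n$, the condition $(r,mn)=1$ is equivalent to $(r,m,n)=1$. We remove it by M\"obius inversion and write $|m-n|=p^jrh$. The sum over $r$ in \eqref{eq:open} becomes
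\begin{equation}\label{eq:switch}
\lambda\Big(\frac{|m-n|}{p^j}\Big)E(m,n),\qquad
E(m,n)=\sum_{z\mid(m,n)}\mu(z)\sum_{h\mid(m-n)/z}\ol\lambda(h)W_0\Big(\frac{|m-n|}{hR_j}\Big).
\end{equation}

We first separate $m$ and $n$ at $p$. On $(\Z/p^{j+1}\Z)^\times$ write
\[
1_{p^j\|y-1}\,G_\rho(y)\,\lambda\Big(\frac{y-1}{p^j}\Big)=\sum_{\nu\bmod p^{j+1}}\gamma(\nu)\nu(y).
\]
Taking $y=m\ol n$ and multiplying by $\lambda(\pm n)$ accounts for $G_\rho(m\ol n)$, for the first factor in \eqref{eq:switch}, and for the condition $p^j\|m-n$.

\begin{lem}\label{lem:gamma}
We have $\gamma(\nu)\ll|k|p^{-2-j}$, unless $j=0$ and $(k,\nu)$ is $(1,1)$ or $(-1,\ol\rho)$. In those two cases $\gamma(\nu)\ll p^{-3/2}$.
\end{lem}

\begin{proof}
For $j\ge1$, the number $\varphi(p^{j+1})\gamma(\nu)$ is $G_\rho(1)$ times the Gauss sum $\sum_{x\bmod p}\lambda(x)\ol\nu(1+p^jx)$, and we use \eqref{eq:G1}. For $j=0$ the sum over $y$ is a Jacobi sum. Expressing it through Gauss sums gives
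\[
|\gamma(\nu)|=\frac{\sqrt p}{(p-1)^3}\Big|\sum_\xi\omega(\xi\rho)\ol{\omega(\xi)}\,\epsilon(\xi\ol\nu)\ol{\epsilon(\xi\ol\nu\lambda)}+O(1)\Big|.
\]
The trivial bound is $O(p^{-3/2})$. Up to $O(1)$, the sum has the form in Proposition~\ref{prop:katz}. For $k>0$ the multisets are $\{\rho,\dots,\rho,\ol\nu\}$ and $\{1,\dots,1,\ol\nu\lambda\}$, with $k$ copies of $\rho$ and of $1$. For $k<0$ they are $\{1,\dots,1,\ol\nu\}$ and $\{\rho,\dots,\rho,\ol\nu\lambda\}$, with $|k|$ copies. Since $\rho\ne1$, they agree only in the two stated cases.
\end{proof}

Next we expand $E(m,n)$, using
\[
1_{m'\equiv n'\ (h)}=\sum_{g\mid(h,m',n')}\frac1{\varphi(h/g)}\sum_{\psi\bmod h/g}\psi(m'/g)\ol\psi(n'/g)
\]
with $m'=m/z$ and $n'=n/z$. Replace $\psi$ by the primitive character that induces it, of conductor $d$. Remove the conditions that $m'/g$ and $n'/g$ be prime to $h/(gd)$ with M\"obius variables $f_1$ and $f_2$. With $f=[f_1,f_2]$ and $s_i=zgf_i$, this gives
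\begin{equation}\label{eq:E}
E(m,n)=\sum_{\substack{z,g,f_1,f_2\\s_1\mid m,\ s_2\mid n}}\mu(z)\mu(f_1)\mu(f_2)\sum_d\ol\lambda(gdf)\sums_{\psi\bmod d}\psi\Big(\frac m{zg}\Big)\ol\psi\Big(\frac n{zg}\Big)\Phi(|m-n|),
\end{equation}
where
\[
\Phi(y)=\sum_l\frac{\ol\lambda(l)}{\varphi(dfl)}W_0\Big(\frac y{gdflR_j}\Big).
\]

Restrict to $d\sim D$ and, by a smooth partition of unity, to $|m-n|\asymp Y\ll X$. Put
\[
H=\frac Y{gDfR_j},\qquad T=Q^\ve\frac XY .
\]
Then $\Phi$ vanishes unless $H\gg1$. The identity
\[
\frac1{\varphi(dfl)}=\frac1{\varphi(df)\,l}\sum_{c\mid l,\ (c,df)=1}\frac{\mu^2(c)}{\varphi(c)},
\]
partial summation and \eqref{eq:burgess} show that $y^i\Phi^{(i)}(y)\ll_iQ^\ve gR_j\sigma(H)/Y$ for $y\asymp Y$.

Insert smooth cutoffs to $m,n\asymp X$, and regard the resulting weight as a function of $\log(m/n)$ and $\log n$. It is supported on a box with sides $O(Y/X)$ and $O(1)$, and it is smooth at these scales. Its Fourier transform is therefore $\ll Q^\ve gR_j\sigma(H)/X$. It is negligible unless the two frequencies are $O(T)$ and $O(Q^\ve)$ respectively. By Fourier inversion and Cauchy--Schwarz, a given choice of $\rho,j,\nu,z,g,f_1,f_2,D,Y$ contributes to $\cV_p$
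\begin{equation}\label{eq:term}
\ll Q^\ve\,\frac{R_j\,\sigma(H)\,|\gamma(\nu)|}{Xz\sqrt{f_1f_2}}\,(\cM_1\cM_2)^{1/2}.
\end{equation}
Here
\[
\cM_1=\sum_{\substack{d\sim D\\(d,p)=1}}\ \sums_{\psi\bmod d}\int_{|t|\ll T}\Big|\sum_m\sqrt{s_1}\,\alpha_\rho(s_1m)\,\nu\psi(m)\,m^{-it}\Big|^2dt,
\]
and $\cM_2$ is defined in the same way with $s_2$ and $\beta_\rho\ol\lambda$ in place of $s_1$ and $\alpha_\rho$.

\subsection{The case $|k|\ge2$}
The characters $\nu\psi$ are induced by distinct primitive characters of conductor at most $2Dp^{j+1}$. From $H\gg1$ and \eqref{eq:room},
\[
D^2p^{2j+2}T\ll Q^\ve\frac{p^2XY}{(gfR)^2}\ll Q^\ve\frac X{gf}.
\]
Hence \eqref{eq:ls} gives
\begin{equation}\label{eq:plain}
\sum_\nu\cM_i\ll Q^\ve\frac X{gf_i}.
\end{equation}
Sum \eqref{eq:term} over the $\nu$ that are not exceptional in Lemma~\ref{lem:gamma}, using $\sigma(H)\le p^{1/2}$. The result is
\[
\ll Q^\ve\frac{|k|Rp^{-3/2}}{zgf_1f_2}.
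\]
The sums over $j,z,g,f_1,f_2,D,Y$ cost a power of $\cL$, and there are $O(P^2)$ pairs $(p,\rho)$. The total is $O(|k|Q^{1+\ve}P^{-1/2})$. This proves Theorem~\ref{thm:k2}.

\subsection{The case $k=-1$ with a M\"obius factor in $V$}
For Theorem~\ref{thm:k1}(a) it remains to treat $j=0$ and $\nu=\ol\rho=\lambda$, where $\gamma(\nu)\ll p^{-3/2}$. In both $\cM_1$ and $\cM_2$, the factors of $U$ are now evaluated at $\psi$, with their variables prime to $p$. The factors of $V$ are evaluated at $\psi\ol\rho$ or at $\psi\rho$. By Lemma~\ref{lem:split} we may treat the polynomial in $\cM_i$ as a single product $U'V'$, with lengths $A'\le A$ and $B'$ satisfying $A'B'=X/s_i$.

We sum \eqref{eq:term} over $p$ and $\rho$ in three ranges.

\smallskip
\emph{The range $H\le P^{3/5}$.} Here $\sigma(H)\ll P^{39/80}$. By \eqref{eq:plain}, the sum is $\ll Q^{1+\ve}P^{-1/80}/(zgf_1f_2)$.

\smallskip
\emph{The terms $d=1$.} Trivially $|U'|^2\ll A'$. By \eqref{eq:ls} for $V'$,
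\[
P^{-2}\sum_{p,\rho}\cM_i\ll Q^\ve A'\Big(T+\frac{B'}{P^2}\Big)\ll Q^\ve\frac X{gf_iP^2},
\]
because $T\ll Q^\ve X/(gfR)$ and $A\ll Q^{1-\Delta}\le R/P^2$. The sum is $\ll Q^{1+\ve}P^{-2}/(zgf_1f_2)$.

\smallskip
\emph{The range $H>P^{3/5}$, $d>1$.} We have $DT\ll Q^\ve X/(gfRH)$, and in particular $D^2T\ll Q^{2+\ve}/P^2$. Apply H\"older's inequality and \eqref{eq:eighth}, with the average $P^{-2}\sum_{p,\rho}$ included in each eighth moment. A smooth factor gives $O(Q^\ve(DT)^2)$, whether or not it is twisted by $\rho$. A M\"obius factor gives $O(Q^{2+4\delta+\ve})$. A M\"obius factor in $V$ gives $O(Q^{2+4\delta+\ve}P^{-2})$, since \eqref{eq:eighth} then covers all $p$ and $\rho$ at once. Thus
\[
P^{-2}\sum_{p,\rho}\cM_i\ll DT\,Q^{1+2\delta+\ve}P^{-1/2}.
\]
As $f\ge\sqrt{f_1f_2}$, the sum of \eqref{eq:term} is
\[
\ll\frac{Q^{1+2\delta+\ve}P^{1/2}}{H\,zgf_1f_2}\le\frac{Q^{1+2\delta+\ve}P^{-1/10}}{zgf_1f_2}.
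\]

Summing over the other parameters completes the proof of \eqref{eq:goal} and of Theorem~\ref{thm:k1}(a).

\subsection{The case $k=-1$ with $V$ short}
We prove Theorem~\ref{thm:k1}(b). Here we may lose only powers of $\cL$.

Fix $q_0$, write $q=q_0r$, and now put $R=Q/q_0$. Fix also the component $\chi_0$ of $\chi$ modulo $q_0$, and absorb it into $u_a$ and $v_b$. Since $r$ has no prime factor up to $\cL^{100}$, almost all characters modulo $r$ are primitive. By \eqref{eq:twist}, it suffices to show that the sum over these $r\sim R$ of
\begin{equation}\label{eq:rough}
\Big|\frac1{\varphi(r)}\sums_{\psi\bmod r}\ol\psi(\pm q_0)\,\ol{\epsilon(\psi)}\,U(\psi)\ol{V(\psi)}\Big|
\end{equation}
is $O(R\cL^{-11})$.

Let $S(x)=\sum u_ae(ax)$. For primitive $\psi$,
\[
\ol{\epsilon(\psi)}U(\psi)=\widetilde U(\psi):=r^{-1/2}\sum_{t\bmod r}\ol\psi(t)S(-t/r).
\]
We use $\widetilde U$ to extend \eqref{eq:rough} to all $\psi$. The additive large sieve gives $\sum_r\varphi(r)^{-1}\sum_\psi|\widetilde U(\psi)|^2\ll R\|u\|_2^2$. With $\ell$ running over primes,
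\[
\frac1{\varphi(r)}\sum_{\psi\text{ imprimitive}}|V(\psi)|^2\ll\sum_{\ell\mid r}\Big(\frac1\ell+\frac Br\Big)\|v\|_2^2\ll\cL^{-99}\|v\|_2^2 .
\]
Since $\|u\|_2^2\|v\|_2^2\ll\cL^{15}$, the added terms are acceptable.

Now execute the sum over $\psi$, and rename $q_0b$ as $b$ and $q_0B$ as $B$. We are left with
\[
\Sigma(r)=r^{-1/2}\sum_{\substack{b\asymp B\\(b,r)=1}}v'_b\sum_au_a\,e\Big(\mp\frac{a\ol b}r\Big),\qquad v'_b\ll\cL^{O(1)}\frac{\tau_4(b)}{\sqrt b}.
\]
In this subsection the exponents $O(1)$ depend only on $C$.

By reciprocity, $e(\mp a\ol b/r)=e(\pm a\ol r/b)\,e(\mp a/(br))$. Put $x_0=A/(BR)$ and $T=1+x_0$. For $x\asymp x_0$, Mellin inversion and the second derivative test give
\[
e(\mp x)=\int h(t)x^{-it}dt,\qquad h(t)\ll T^{-1/2}(1+|t|/T)^{-100}.
\]
For the other exponential put $g=(a,b)$. Expand $e(\pm(a/g)\ol r/(b/g))$ in characters modulo $b/g=dl$, where $d$ is the conductor. The Gauss sums have modulus at most $\sqrt d$. The part of $\Sigma(r)$ with given $g$, $l$ and $d\sim D$, so that $glD\asymp B$, is therefore
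\[
\frac{1_{(r,gl)=1}}{\sqrt r}\sum_{d\sim D}\ \sums_{\psi\bmod d}\int c(\psi,t)\,U_{g,l}(\psi,t)\,\ol\psi(r)r^{it}h(t)\,dt,
\]
where $c(\psi,t)$ does not depend on $r$, and
\[
|c(\psi,t)|\le\frac{|v'_{gdl}|\sqrt d}{\varphi(dl)},\qquad U_{g,l}(\psi,t)=\sum_{(a,l)=1}u_{ga}\psi(a)a^{-it}.
\]

We treat $|t|\le T$. The ranges $|t|\sim2^iT$ give the same bounds times geometrically decreasing factors, and $|t|>Q^3$ is negligible. By \eqref{eq:ls},
\begin{equation}\label{eq:Ugl}
\sum_{d\sim D}\ \sums_\psi\int_{-T}^T|U_{g,l}|^2dt\ll\cL^{O(1)}\frac{\tau_4(g)^2}g\Big(\frac Ag+D^2T\Big).
\end{equation}
Apply Cauchy--Schwarz over all $r\sim R$, and then the dual of \eqref{eq:ls}. The mean of the absolute value of our part is
\[
\ll\cL^{O(1)}\frac{\tau_4(g)^2\tau_4(l)}{gl}D^\ve J^{1/2},\qquad J=\frac{(A/g+D^2T)(1+D^2T/R)}{RTlD^2}.
\]
Expanding, and using \eqref{eq:length} and the bound for $B$,
\[
J\ll\frac{x_0}{TD}+\frac A{R^2}+\frac1R+\frac{B^2T}{R^2}\ll\frac{\min(1,x_0)}D+Q^{-\Delta}.
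\]
The sums over $g$ and $l$ cost $\cL^{O(1)}$. We are therefore done if $x_0\ll Q^{-\Delta}$. In any case we are done with the terms $D>\cL^{C_1}$, for a large constant $C_1$.

In the remaining case $U$ contains both M\"obius factors, and \eqref{eq:length} forces $g\ll B\ll Q^{1/2}$. Apply Lemma~\ref{lem:split} to $U_{g,l}$. In each resulting product, one M\"obius factor has length $N$ with $Q^{3/20}\ll N\ll Q^{1/2+\delta}$. Its character $\chi_0\psi$ has modulus at most a fixed power of $\cL$. Bound this factor by \eqref{eq:sw}, and apply \eqref{eq:ls} to the product of the others. This replaces $A/g+D^2T$ in \eqref{eq:Ugl} by $\cL^{-2C'}A/g+ND^2T$. Since $T\ll Q^{1-\Delta}$, it replaces $J$ by $O(\cL^{-2C'}+Q^{-\Delta})$. Taking $C'$ large completes the proof of Theorem~\ref{thm:k1}.

\section{Mollified moments}\label{sec:moll}

In this section $\delta=\beta^{12}$ and $\Delta=\beta^8$. Let $\cQ$ be the set of $q\sim Q$ such that $q_0\le\cL^{100/\beta}$ and $p\|q$ for some prime $p\in(Q^{320\delta},Q^{\Delta/3}]$. We have $\sum_{q\le2Q}\log q_0\ll Q\log\cL$. By an upper bound sieve, $O(\delta Q/\Delta)$ moduli have no such prime $p$. Hence $\cQ$ omits $O(\beta Q)$ moduli, with an absolute constant. We write
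\[
x_q\approx y_q\qquad\text{if}\qquad\sum_{q\in\cQ}|x_q-y_q|=o(Q).
\]

By smoothing a linear function, choose $w$ supported in $[0,\frac12+\delta]$ with
\begin{equation}\label{eq:w}
w(0)=1,\qquad|w'|\le3,\qquad\int_0^\infty w'^2\le2-3\delta .
\end{equation}
Our mollifier is $M=M_w$, and we put $Z=LM$.

A smooth cutoff gives $w=w_1+w_2$, with $w_1$ supported in $[0,\frac12-4\Delta]$ and $w_2$ supported in $[\frac12-5\Delta,\frac12+\delta]$. We can arrange that $w_2\ll\Delta$ and $w_2'\ll1$ with absolute constants. Choose also $\Psi_1$ with values in $[0,1]$, equal to $1$ on $[0,\frac12-11\Delta]$, supported in $[0,\frac12-10\Delta]$, and with $|\Psi_1'|\le2/\Delta$. Put
\[
w_3=w+w_2,\qquad\Psi_2=\Psi_q-\Psi_1,\qquad\Psi_3=2\Psi_q-\Psi_1,
\]
and define
\[
M_i=M_{w_i},\qquad L_i=S_{\Psi_i}+\epsilon\,\ol{S_{\Psi_i}},\qquad Z_c=L_2M_2 .
\]
Thus $Z_c$ is the product of the two tails.

All the sums below have at most two smooth variables and two M\"obius variables. Each carries a weight $\Omega(\log n_1/\cL,\dots)$ whose derivatives are bounded uniformly in $q$, and each has total length at most $Q^{2-2\Delta}$. Split such a sum into $O(\cL^4)$ dyadic pieces and separate the variables by Mellin inversion. Each piece becomes an integral of blocks that do not depend on $q$, against a kernel that decays rapidly, uniformly in $q$. This gives two rules.
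\begin{enumerate}
\item[(R1)] Weighted by $\epsilon^j$ with fixed $|j|\ge2$, the sum has average $\approx0$, by Theorem~\ref{thm:k2}.
\item[(R2)] With no weight $\epsilon^j$, its average is its diagonal plus $o(1)$, by Proposition~\ref{prop:orth}. The diagonal is evaluated in Proposition~\ref{prop:diag}.
\end{enumerate}
We call a sum \emph{balanced} if the variables carrying $\chi$, as opposed to $\ol\chi$, include equally many of each kind. By Proposition~\ref{prop:diag}, an unbalanced diagonal is $o(1)$.

\subsection{Mollified first moments}

\begin{prop}\label{prop:first}
For fixed $k$ we have $\av{\epsilon^k}\approx1_{k=0}$ and $\av{\epsilon^kZ}\approx1_{k=0}$.
\end{prop}

\begin{proof}
The first claim follows from (R1) and Proposition~\ref{prop:orth}. For $k\ne\pm1$ write $Z=S_\Upsilon M$ and use (R1) or (R2); the diagonal is $\Upsilon(0)w(0)=1$. For $k=\pm1$ write $\epsilon^kZ=\epsilon^{k+1}\ol{S_\Upsilon}M$. The exponent is now $2$ or $0$, and the sum is unbalanced.
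\end{proof}

\subsection{Mollified second moments}

\begin{prop}\label{prop:second}
There is a real constant $c_2\le1+\int_0^\infty w'^2$ such that, for fixed $k$,
\[
\av{\epsilon^k(Z^2-Z_c^2)}\approx1_{k=0},\qquad\av{\epsilon^k(|Z|^2-|Z_c|^2)}\approx c_2\,1_{k=0}.
\]
\end{prop}

\begin{proof}
Up to negligible errors,
\begin{align}
Z^2-Z_c^2&=L^2M_1M_3+L_1L_3M_2^2,\label{eq:Y1}\\
|Z|^2-|Z_c|^2&=\Re\big(|L|^2M_1\ol{M_3}\big)+\Re\big(L_1\ol{L_3}\big)|M_2|^2.\label{eq:Y2}
\end{align}

\emph{The first terms.} As $L^2=\epsilon|L|^2$, we must average $\epsilon^j|L|^2$ against $M_1M_3$, $M_1\ol{M_3}$ or $\ol{M_1}M_3$. For $j\ne\pm1$ we use \eqref{eq:afe2}. For $j=\pm1$ we use \eqref{eq:afe3} or its conjugate. The weights $\epsilon^{\pm1}$ then never occur. The total length is at most $Q^{2-3\Delta+\delta}$, so (R1) and (R2) apply.

Balanced diagonals occur only for $k=0$. In \eqref{eq:Y1} the diagonal is $\Theta_q(0)w_1(0)w_3(0)=1+o(1)$. In \eqref{eq:Y2}, Proposition~\ref{prop:diag} gives the limit
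\begin{multline}\label{eq:main1}
2\int_0^\infty\!\!\int_0^\infty\Big(\Theta''(2x)\,w_1w_3(y)+\Theta'(2x)\,(w_1w_3)'(y)+\Theta(2x)\,w_1'w_3'(y)\Big)dx\,dy\\
=1+\int_0^\infty w_1'w_3'=1+\int_0^\infty w'^2-\int_0^\infty w_2'^2 .
\end{multline}

\emph{The second terms.} Multiply out $L_1$ and $L_3$. In each resulting block the two smooth lengths have product $\ll Q^{1-9\Delta}$. The M\"obius lengths are $\gg Q^{1/2-5\Delta}$ and $\ll Q^{1/2+\delta}$. Hence $AB\ll Q^{2-7\Delta}$.

The weights $\epsilon^{\pm1}$ do occur now, and by conjugation we need only consider $\epsilon^{-1}U\ol V$. There are three cases.
\begin{itemize}
\item If $V$ contains no M\"obius factor, then $B\ll Q^{1-9\Delta}$ and $U$ contains both. Theorem~\ref{thm:k1}(b) applies.
\item If $V$ contains a M\"obius factor and $B\le Q^{1-\Delta}$, then $A/B\ll Q^{1-9\Delta}Q^{5\Delta+\delta}\le Q^{1-3\Delta}$. Theorem~\ref{thm:k1}(b) applies again.
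\item If $V$ contains a M\"obius factor and $B>Q^{1-\Delta}$, then $A\ll Q^{1-6\Delta}$. Theorem~\ref{thm:k1}(a) applies, and gives $O(Q^{1-\delta+\ve})$ because $P\ge Q^{320\delta}$.
\end{itemize}
So only the diagonals survive.

In \eqref{eq:Y1} the balanced diagonal vanishes, since $w_2(0)=0$. In \eqref{eq:Y2} balanced diagonals arise only for $k=0$, from $S_{\Psi_1}\ol{S_{\Psi_3}}|M_2|^2$ and its conjugate. On the support of $\Psi_1$ we have $\Psi_3\to2-\Psi_1$. Using $\int w_2w_2'=0$, Proposition~\ref{prop:diag} gives the limit
\[
-2\int_0^\infty\Psi_1'^2\int_0^\infty w_2^2+2\int_0^\infty\Psi_1(2-\Psi_1)\int_0^\infty w_2'^2\le\int_0^\infty w_2'^2 .
\]
Adding \eqref{eq:main1} proves the proposition.
\end{proof}

\subsection{The product of the tails}

\begin{prop}\label{prop:corner}
For large $Q$, we have $\av{|Z_c|^2}\le\beta^{14}$ for all but $O(\beta Q)$ moduli $q\sim Q$, with an absolute constant.
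\end{prop}

\begin{proof}
We have $|Z_c|\le2|S_{\Psi_q-\Psi_1}M_2|$. If $\phi$ does not depend on $q$ and is supported in $[0,\frac12+\Delta]$, then $S_\phi M_2$ is a Dirichlet polynomial of length less than $Q^2$. The large sieve and Proposition~\ref{prop:diag}, with modulus $1$, give
\[
\sum_{q\le2Q}\ \sums_{\chi\bmod q}|S_\phi M_2|^2\ll Q^2\Big(\iint\big(\phi'(x)w_2(y)+\phi(x)w_2'(y)\big)^2dx\,dy+o(1)\Big).
\]
For $\phi=\Psi_Q-\Psi_1$ the integrand is, in the limit, $O(1)$ and supported on a box with sides $O(\Delta)$. So the right side is $O(\Delta^2Q^2)$.

The dependence on $q$ adds only $o(Q^2)$. Indeed $|S_{\Psi_q-\Psi_Q}|\le\int_Q^{2Q}|S_{y\partial_y\Psi_y}|\,dy/y$, and $y\partial_y\Psi_y\to0$ in $C^\infty$. Since $\sum_{q\sim Q}1/\varphi^+(q)\ll1$, Cauchy--Schwarz gives
\[
\sum_{q\sim Q}\av{|Z_c|^2}^{1/2}\ll\Delta Q=\beta^8Q .
\]
The claim follows from Markov's inequality.
\end{proof}

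\section{Non-Vanishing}

Call $\chi$ \emph{bad} if $|L|\le1/\log q$. Put
\[
\cG=1-\Re Z+\tfrac18\big(|Z|^2-|Z_c|^2\big)+\tfrac18\Re\big(Z^2-Z_c^2\big).
\]
Then $(1-\frac12\Re Z)^2\le\cG+\frac14|Z_c|^2$. Since $1\le(1-\frac12\Re Z)^2+|Z|$, every $\chi$ satisfies
\begin{equation}\label{eq:detect}
1_{\chi\text{ bad}}\le\cG+\tfrac14|Z_c|^2+\frac{|M|}{\log q}.
\end{equation}
Orthogonality over all characters gives $\av{|M|^2}\ll\cL q/\varphi^+(q)\ll\cL^{3/2}$. Propositions~\ref{prop:first} and \ref{prop:second} give
\begin{equation}\label{eq:G}
\av{\epsilon^k\cG}\approx c\,1_{k=0},\qquad c=\frac{1+c_2}8\le\frac14+\frac18\int_0^\infty w'^2 .
\end{equation}

For an interval $I$, let $f^-\le1_I\le f^+$ be Selberg's trigonometric polynomials of degree $K$ \cite[Chapter 1]{Mon94}. They are bounded by an absolute constant, and
\[
\widehat{f^\pm}(0)=|I|\pm\frac1{K+1},\qquad|\widehat{f^\pm}(k)|\le|I|+\frac1{K+1}.
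\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=\lceil\beta^{-14}\rceil$. After discarding $O(\beta Q)$ moduli we have $\av{|Z_c|^2}\le\beta^{14}$ and
\begin{equation}\label{eq:sumk}
\sum_{|k|\le K}\Big(\big|\av{\epsilon^k}-1_{k=0}\big|+\big|\av{\epsilon^k\cG}-c\,1_{k=0}\big|\Big)=o(1).
\end{equation}
These conditions do not involve $I$. Averaging $f^\pm(\theta_\chi)$ gives
\[
\frac{\varphi^+(q,I)}{\varphi^+(q)}=|I|+O(\beta^{14}).
\]
By \eqref{eq:w} and \eqref{eq:G} we have $c\le\frac12-\frac38\delta$. Multiplying \eqref{eq:detect} by $f^+(\theta_\chi)\ge0$ and averaging gives
\[
\frac{\varphi^+(q,I)-N(q,I)}{\varphi^+(q)}\le\Big(\frac12-\frac38\beta^{12}\Big)|I|+O(\beta^{14}).
\]
Both constants are absolute once $Q$ is large. If $|I|\ge\beta$, the proportion of bad characters among those with $\theta_\chi\in I$ is therefore at most $\frac12-\frac38\beta^{12}+O(\beta^{13})$. This is at most $\frac12-\frac14\beta^{12}$ for small $\beta$.
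\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first claim follows by letting $\beta\to0$ in Theorem~\ref{thm:main}. Consequently, the negative terms of $\sum_{q\le Q}\big(N(q,I)-\frac12\varphi^+(q,I)\big)$ add up to $o(Q^2)$. Now fix a small $\beta\le|I|$. Since $\varphi^+(q)\gg q$ for a positive proportion of moduli, the $q\sim Q/2$ covered by Theorem~\ref{thm:main} contribute $\gg\beta^{13}Q^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
We may assume $\ve\le1/40$. Put $\Delta=\ve/3$ and $\delta=0$. We may also assume $8\eta<\Delta/3$, as otherwise the claim is empty. Let $\cQ$ now consist of the $q\sim Q$ with $p\|q$ for some prime $p\in(Q^{8\eta},Q^{\Delta/3}]$. It omits $O(\eta Q/\ve)$ moduli.

Choose $w$ supported in $[0,\frac12-4\Delta]$ with $w(0)=1$ and $\int w'^2\le2+20\Delta$. Then $w_2=0$ and $Z_c=0$. The proofs of Propositions~\ref{prop:first} and \ref{prop:second} apply unchanged, and they no longer use Theorem~\ref{thm:k1}. So \eqref{eq:G} holds with $c\le\frac12+\frac52\Delta$.

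Take $K=\lceil Q^\eta\cL\rceil$. For $|k|\ge4$ those proofs use only Theorem~\ref{thm:k2}, with exponents of size $O(|k|)$. That theorem also applies to $|M|^2$. Hence
\[
\sum_{q\in\cQ}\ \sum_{4\le|k|\le K}\Big(|\av{\epsilon^k}|+|\av{\epsilon^k\cG}|+|\av{\epsilon^k|M|^2}|\Big)\ll K^{3/2}Q^{1-2\eta+o(1)}=o(Q).
\]
After discarding $o(Q)$ more moduli, \eqref{eq:sumk} holds and $\sum_{|k|\le K}|\av{\epsilon^k|M|^2}|\ll\cL^{3/2}$.

Let $|I|\ge Q^{-\eta}$. Then $\widehat{f^\pm}(k)\ll|I|$, so $\varphi^+(q,I)=(1+o(1))|I|\varphi^+(q)$. By Cauchy--Schwarz, $\av{f^+(\theta_\chi)|M|}\ll|I|\cL^{3/4}$. Now \eqref{eq:detect} shows that the proportion of bad characters among those with $\theta_\chi\in I$ is at most $\frac12+\frac52\Delta+o(1)\le\frac12+\ve$.
\end{proof}

\appendix
\section{Evaluation of the diagonal sums}

Consider two or four variables $n_i$. Half of them are smooth, with sign $\sigma_i=1$, and half are M\"obius variables, with sign $\sigma_i=-1$. Partition the indices into sets $J$ and $J'$. Let $\Omega$ be smooth, with support in a fixed compact set and with bounded derivatives of each order. For $1\le q\le2Q$ put
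\[
\cD=\sum_{\substack{\prod_Jn_i=\prod_{J'}n_i\\(n_i,q)=1}}\frac{\prod_{\sigma_i=-1}\mu(n_i)}{\prod_i\sqrt{n_i}}\ \Omega\Big(\frac{\log n_1}{\cL},\frac{\log n_2}{\cL},\dots\Big).
\]

\begin{prop}\label{prop:diag}
The following hold uniformly in $q$ and $\Omega$.
\begin{enumerate}
\item[(i)] If $J$ or $J'$ is empty, then $\cD=\Omega(0)$.
\item[(ii)] If $\sum_J\sigma_i\ne0$, then $\cD=o(1)$.
\item[(iii)] If $n_1,n_2$ are smooth, $n_3,n_4$ are M\"obius variables, and $J=\{1,3\}$, then
\[
\cD=\int_0^\infty\!\!\int_0^\infty\big((\partial_1+\partial_4)(\partial_2+\partial_3)\Omega\big)(x,x,y,y)\,dx\,dy+o(1).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) is clear. For the others we use the Fourier method familiar from smoothed Selberg sieves, as in \cite{Pol14}. Extend $\Omega$ to a compactly supported smooth function on the whole space, and write
\[
\Omega(x)=\int\widehat\Omega(t)\,e^{-\sum_jz_jx_j}\,dt,\qquad z_j=1+it_j,
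\]
with $\widehat\Omega$ rapidly decaying. Put $s_j=z_j/\cL$, and let $\zeta_q$ be the zeta function without its Euler factors at the primes dividing $q$. Comparing Euler products gives
\[
\cD=\int\widehat\Omega(t)\,E_q(s)\prod_{i\in J,\ j\in J'}\zeta_q(1+s_i+s_j)^{\sigma_i\sigma_j}\,dt .
\]
Here $E_q$ is an absolutely convergent product over primes not dividing $q$. It and its first derivatives are bounded for $\Re s_j\ge0$, uniformly in $q$.

The product of zeta functions is $O(\cL^4)$, so we may restrict to $|t_j|\le\cL^{1/2}$. In that range
\[
\zeta_q(1+s_i+s_j)=(1+o(1))\frac{\varphi(q)}q\,\frac{\cL}{z_i+z_j},
\]
because $\sum_{\ell\mid q}(\log\ell)/\ell\ll\log\cL$. The exponents $\sigma_i\sigma_j$ add up to $-(\sum_J\sigma_i)^2$. Since $\cL\varphi(q)/q\to\infty$, this proves (ii).

In (iii) the exponents add up to zero. At $s=0$ the local factor of the original series at $\ell$ is $\sum_{n\ge0}(1*\mu)(\ell^n)^2\ell^{-n}=1$. Hence $E_q(0)=1$, and
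\[
\cD=\int\widehat\Omega(t)\,\frac{(z_1+z_4)(z_2+z_3)}{(z_1+z_2)(z_3+z_4)}\,dt+o(1).
\]
Inserting $(z_1+z_2)^{-1}=\int_0^\infty e^{-(z_1+z_2)x}dx$, and the same formula for $z_3+z_4$, gives (iii).
\end{proof}

\end{document}
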